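\documentclass{amsart}

\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{microtype}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\Bbbk}
\newcommand{\Kb}{\overline{\Bbbk}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\can}{\mathsf{can}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

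\title[Reconstruction over rings and non-linear group schemes]{Tannaka reconstruction over commutative rings and non-linear affine group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct a smooth commutative affine group scheme over $\Fp[s_1,s_2,s_3]$ which has no faithful representation on a vector bundle. Its classifying stack is smooth and has affine diagonal, but fails the resolution property. In any characteristic, we prove that all flat Hopf algebras over a regular domain can be reconstructed from their finitely generated projective comodules if and only if the domain has dimension at most two. The same bound decides whether rigidity of these comodules forces an antipode on a flat bialgebra, or a preantipode on a flat coquasi-bialgebra.
\end{abstract}

\maketitle

\section*{Introduction}

Over a field, a coalgebra is determined by its finite-dimensional comodules together with their underlying vector spaces. This is the first half of Tannaka duality \cite{SR}, and the finiteness property behind it is also the reason why an affine algebraic group is a group of matrices. Further structure can then be read off from the category. By Ulbrich's theorem \cite{Ul}, a bialgebra has an antipode exactly when its finite-dimensional comodules have duals. By \cite{Sch} and \cite{AP}, the same condition on a coquasi-bialgebra amounts to the existence of a preantipode.

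In \cite{Sar}, building on work of Majid \cite{Maj}, Saracco developed the reconstruction over an arbitrary commutative ring $\K$, with finitely generated projective modules in place of finite-dimensional spaces. He proved that the coquasi-bialgebra reconstructed from a rigid category has a preantipode. To apply this to a given flat coquasi-bialgebra $B$, one has to know that reconstruction from the comodules of $B$ gives back $B$. Such a $B$ is called \emph{Galois} in \cite[\S2.5]{Sar}, where the property is taken as a hypothesis. It is known to hold over Dedekind rings \cite{Se,SR,DH}. See also \cite{We} for valuation rings and \cite{Scp} for a general categorical criterion.

For finitely generated commutative Hopf algebras the question is much older. In that case the Galois property implies that the group scheme is \emph{linear}, that is, a closed subgroup of some $\GL_n$. Flat affine group schemes of finite type are linear over Dedekind rings \cite[1.4.5]{BT}. The extension to regular bases of dimension two goes back to \cite[VI$_{\mathrm B}$, 11.11.1]{SGA3} and to Thomason \cite{Th}. Whether the bound on the dimension can be removed has, as far as we know, remained open, even for smooth groups. The classical non-linear examples, such as tori over a nodal curve \cite[X]{SGA3}, live over singular bases. A related problem comes from Totaro's work \cite{To}. A noetherian stack with affine stabilizers which has the resolution property must have affine diagonal, and one would like to know whether the converse holds for smooth stacks.

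We answer both questions in the negative in Section \ref{sec:smooth}. For every prime $p$ we construct a commutative group law on affine $3$-space over $\Fp[s_1,s_2,s_3]$, which for $p=2$ is
\[
z\star z'=z+z'+\det(s,z,z')^4\,s .
\]
We prove that every representation of this group on a vector bundle is trivial on the fibre over $s=0$ (Theorem \ref{th:smooth}). Thus the group is not linear, and its classifying stack is not even a quotient stack (Corollary \ref{cor:stack}). The dimension of the base is the least possible. The failure persists over the completed local ring at the origin, although the group becomes $\Ga^3$ over every Artin local ring. The proof is elementary: we find a filtration of the coordinate ring such that the comultiplication at least triples every positive weight, whereas it can at most double the largest weight of a matrix of coefficients.

In Section \ref{sec:tree} we replace the Frobenius map by an infinite binary tree, which allows us to work in any characteristic at the price of finite generation. Over every noetherian domain of dimension at least three we obtain a free commutative Hopf algebra which is not Galois, and a non-zero free coalgebra with no non-zero finitely generated projective comodule. Here ``free'' refers to the underlying module. It follows that, over a regular domain, the Galois hypothesis of \cite{Sar} is automatic exactly in dimension at most two. This is also the exact range in which rigidity detects antipodes and preantipodes (Theorem \ref{th:main}). We do not know whether a non-linear smooth affine group scheme exists over a regular domain of characteristic zero.

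\section{Galois coalgebras and their coefficients}

This section fixes the notation and contains the positive half of the picture. No novelty is claimed for it.

\subsection{Comodules and the canonical map}

Throughout, $\K$ is a commutative ring and $\otimes$ stands for $\otimes_\K$. For a coalgebra $(C,\Delta,\varepsilon)$, let ${^C\M_f}$ be the category of left $C$-comodules which are finitely generated and projective over $\K$, and let $\cU$ be its forgetful functor. We write $v\mapsto\sum v_{-1}\otimes v_0$ for a coaction, and $\xi*\eta=(\xi\otimes\eta)\Delta$ for the convolution of $\xi,\eta\in C^*$.

The coalgebra reconstructed from $\cU$ is the coend $H_\cU$. It is spanned by bilinear symbols $[v\otimes\phi]_V$, with $V\in{^C\M_f}$, $v\in V$ and $\phi\in V^*$, subject to
\begin{equation}\label{eq:coend}
[f(v)\otimes\psi]_W=[v\otimes\psi f]_V
\end{equation}
for all colinear $f:V\to W$. Every $\phi\in V^*$ gives a colinear map $\hat\phi:V\to C$, $v\mapsto\sum v_{-1}\phi(v_0)$, which satisfies $\varepsilon\hat\phi=\phi$.

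\begin{definition}
The coalgebra $C$ is \emph{Galois} if the map $\can_C:H_\cU\to C$ given by $[v\otimes\phi]_V\mapsto\hat\phi(v)$ is bijective.
\end{definition}

Call a square matrix $\rho=(\rho_{ab})$ with entries in $C$ \emph{multiplicative} if
\begin{equation}\label{eq:mult}
\Delta(\rho_{ab})=\sum_d\rho_{ad}\otimes\rho_{db}\qquad\text{for all }a,b .
\end{equation}
We impose no condition on $\varepsilon(\rho)$. Multiplicative matrices remain multiplicative after any extension of scalars.

\begin{lemma}\label{lem:coeff}
Let $V\in{^C\M_f}$ have a finite dual basis $(v_a,\phi_a)$, and put $\rho_{ab}=\hat\phi_b(v_a)$. Then $\rho$ is multiplicative, the coaction sends $v_a$ to $\sum_b\rho_{ab}\otimes v_b$, and $v_a=\sum_b\varepsilon(\rho_{ab})v_b$. As $V$ varies, the entries of these matrices span the image of $\can_C$.
\end{lemma}

\begin{proof}
The formula for the coaction follows by expanding the second tensor factor in the dual basis. Applying $C\otimes\hat\phi_b$ to it gives \eqref{eq:mult}, and applying $\varepsilon\otimes V$ gives the formula for $v_a$. Finally, the elements $v_a\otimes\phi_b$ span $V\otimes V^*$.
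\end{proof}

\begin{lemma}\label{lem:linear}
Let $H$ be a finitely generated commutative Hopf algebra. Then $\Spec H$ is linear if and only if $\can_H$ is surjective.
\end{lemma}

\begin{proof}
A homomorphism $\Spec H\to\GL_n$ is the same as a comodule structure on $\K^n$. If it is a closed immersion, then $H$ is generated as an algebra by the coefficients of this comodule and of its dual. The image of $\can_H$ is a subalgebra, since ${^H\M_f}$ is closed under tensor products, so it equals $H$.

Conversely, let $\can_H$ be surjective. By taking a direct sum we find one $V$ whose coefficients generate $H$. By adding a complement with trivial coaction we may take $V$ free. The corresponding map $\K[\GL_n]\to H$ is then surjective.
\end{proof}

For coquasi-bialgebras and preantipodes we refer to \cite[\S1]{Sar}. We only need the following three facts from that paper. If $B$ is a coquasi-bialgebra, then so is $H_\cU$, and $\can_B$ is a morphism of coquasi-bialgebras \cite[\S2.1]{Sar}. If ${^B\M_f}$ is right rigid, then $H_\cU$ has a preantipode \cite[\S2.4]{Sar}. A preantipode of an ordinary bialgebra, viewed with the trivial reassociator, is an antipode \cite[\S1.2 and \S2.4]{Sar}. The first two facts give the next statement.

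\begin{proposition}[Saracco]\label{prop:saracco}
If $B$ is a Galois coquasi-bialgebra and ${^B\M_f}$ is right rigid, then $B$ has a preantipode.
\end{proposition}

\subsection{Rings of dimension at most two}

Regular rings are understood to be noetherian. The following is the reflexive hull argument known for group schemes (cf.\ \cite{Th}), written out for an arbitrary flat coalgebra.

\begin{proposition}\label{prop:dimtwo}
Over a regular domain $\K$ of dimension at most two, every flat coalgebra $C$ is Galois.
\end{proposition}

\begin{proof}
By flatness, kernels of colinear maps are subcomodules, and every finite subset of $C$ lies in a subcomodule $M$ which is finitely generated over $\K$ \cite[\S1]{Se}. We claim that $M$ is contained in a subcomodule which is finitely generated and projective.

Let $K$ be the fraction field of $\K$, and view $C$ inside $K\otimes C$. We identify $M^{**}$ with the set of $x\in KM$ such that $\phi(x)\in\K$ for all $\phi\in M^*$. As the dual of a finitely generated module, $M^{**}$ is a second syzygy, and hence it is projective. Since $C$ is flat, the inclusion $M\to C$ factors through a free module of finite rank. It therefore extends to $M^{**}$, which shows that $M^{**}\subseteq C$.

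Let $\mathfrak a=(a_1,\dots,a_r)$ be the annihilator of $M^{**}/M$. It lies in no prime of height at most one, because $M$ is free at such primes. The module $N=\{x\in C\mid\mathfrak ax\subseteq M\}$ is the kernel of the colinear map $C\to(C/M)^r$, $x\mapsto(a_ix)_i$. So it is a subcomodule, and it contains $M^{**}$. If $x\in N$ and $\phi\in M^*$, then $x\in KM$ and $\mathfrak a\,\phi(x)\subseteq\K$, so that $\phi(x)\in\K$ by normality. Hence $N=M^{**}$, and the claim is proved.

Thus $C$ is the directed union of its subcomodules $N\in{^C\M_f}$. Define $\iota:C\to H_\cU$ by $\iota(x)=[x\otimes\varepsilon|_N]_N$, for any such $N$ containing $x$. By \eqref{eq:coend} this does not depend on $N$, and clearly $\can_C\,\iota$ is the identity. Given $[v\otimes\phi]_V$, choose $N\supseteq\hat\phi(V)$. Then
\[
\iota\hat\phi(v)=[\hat\phi(v)\otimes\varepsilon|_N]_N=[v\otimes\varepsilon\hat\phi]_V=[v\otimes\phi]_V .
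\]
So $\iota$ is inverse to $\can_C$.
\end{proof}

\subsection{Regular triples}\label{ssec:triples}

Our examples depend on a triple $s=(s_1,s_2,s_3)$ in $\K$. We always write $I$ for the ideal it generates and $\Kb=\K/I$. The triple is \emph{regular} if $I\neq\K$ and each $s_i$ is a non-zero-divisor modulo the preceding ones. In that case the following hold, with no noetherian assumption \cite[Theorems 16.1 and 16.2]{Mat}.
\begin{itemize}
\item[(R1)] The assignment $X_i\mapsto s_i+I^2$ defines an isomorphism of graded rings from $\Kb[X_1,X_2,X_3]$ to $\bigoplus_{n\geq0}I^n/I^{n+1}$.
\item[(R2)] The triple $(s_1^n,s_2^n,s_3^n)$ is regular for every $n\geq1$.
\end{itemize}
We call $s$ \emph{admissible} if its image in some commutative $\K$-algebra is regular.

\begin{lemma}\label{lem:admissible}
Every noetherian ring $\K$ of dimension at least three contains an admissible triple.
\end{lemma}

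\begin{proof}
Choose a prime $\mathfrak p$ of height three and a triple $s$ which is a system of parameters of $\K_{\mathfrak p}$. If $\K_{\mathfrak p}$ is Cohen--Macaulay, for instance if $\K$ is regular, then $s$ is regular in $\K_{\mathfrak p}$. In general we use the theorem of Hochster--Huneke and Andr\'e \cite{HH,An}: every noetherian local ring has a commutative algebra in which all its systems of parameters become regular sequences generating proper ideals.
\end{proof}

\section{A smooth affine group scheme which is not linear}\label{sec:smooth}

In this section $p$ is a prime, $q=p^2$, and $\K$ is a commutative $\Fp$-algebra with a triple $s$. The letters $X$, $z$, $z'$, $z''$ stand for triples of indeterminates.

\subsection{The group law}

The linear forms $\ell_2=X_2z_1-X_1z_2$ and $\ell_3=X_3z_1-X_1z_3$ are unchanged by the translations $z\mapsto z+tX$. Modulo $X_1$ we have $\ell_2^{p-1}\ell_3\equiv X_2^{p-1}X_3z_1^p$. Hence
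\[
g(X,z)=\frac{X_2^{p-1}X_3z_1^p-\ell_2^{p-1}\ell_3}{X_1}
\]
lies in $\Fp[X,z]$. It is homogeneous of degree $p-1$ in $X$ and of degree $p$ in $z$, and
\begin{equation}\label{eq:g}
g(X,z+tX)=g(X,z)+X_1^{p-1}X_2^{p-1}X_3\,t^p .
\end{equation}
We put
\[
c(X,z,z')=g(X,z+z')-g(X,z)-g(X,z').
\]
For $p=2$ one finds $g=X_1z_2z_3+X_2z_1z_3+X_3z_1z_2$ and $c=\det(X,z,z')$.

\begin{lemma}\label{lem:cocycle}
The polynomial $c$ has the following properties.
\begin{enumerate}
\item It is symmetric in $z,z'$, it vanishes for $z'=0$ and for $z'=-z$, and
\[
c(X,z,z')+c(X,z+z',z'')=c(X,z',z'')+c(X,z,z'+z'').
\]
\item $c(X,z+tX,z'+t'X)=c(X,z,z')$.
\item It is non-zero, and homogeneous of degree $p-1$ in $X$ and of degree $p$ in $(z,z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definition and from $g(X,-z)=-g(X,z)$. Part (2) follows from \eqref{eq:g} and $(t+t')^p=t^p+t'^p$. For (3), the degrees are those of $g$. At $X=(1,0,0)$ we have $g=z_2^{p-1}z_3$, so there $c$ takes the value $1$ at $z=(0,1,0)$, $z'=(0,0,1)$.
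\end{proof}

For a commutative $\K$-algebra $T$ and $z,z'\in T^3$, set
\begin{equation}\label{eq:law}
z\star z'=z+z'+c(s,z,z')^q\,s .
\end{equation}

\begin{proposition}\label{prop:group}
Formula \eqref{eq:law} defines a smooth commutative affine group scheme $G$ over $\K$, with coordinate Hopf algebra $H=\K[z_1,z_2,z_3]$. It becomes isomorphic to $\Ga^3$ over each of the rings $\K[1/s_i]$ and $\K/I^n$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cocycle}(2) and the additivity of $q$-th powers,
\[
(z\star z')\star z''=z+z'+z''+\big(c(s,z,z')+c(s,z+z',z'')\big)^q\,s ,
\]
and similarly for $z\star(z'\star z'')$. By Lemma \ref{lem:cocycle}(1), the law is therefore associative and commutative, with unit $0$ and inverse $-z$.

Let $h(z)$ be any polynomial such that $h(z+z')-h(z)-h(z')=c(s,z,z')$. Lemma \ref{lem:cocycle}(2) shows that $\theta_h(z)=z+h(z)^qs$ is a homomorphism $\Ga^3\to G$. For $h=g(s,z)$ it is the identity modulo $I$, and hence an isomorphism modulo $I^n$. Over $\K[1/s_i]$ we take instead
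\[
h=g(s,z)-s_1^{p-1}s_2^{p-1}s_3\,(z_i/s_i)^p .
\]
By \eqref{eq:g} this $h$ is invariant under $z\mapsto z+ts$, so $\theta_h$ has the inverse $z\mapsto z-h(z)^qs$.
\end{proof}

Translating along a fixed direction by an invariant amount is a familiar device, used for instance in Nagata's automorphism \cite{Na}. What matters here is that the invariant $c$ has larger degree in $(z,z')$ than in $X$.

\subsection{The weight filtration}

In this subsection $s$ is regular. Let $\K[x]$ be a polynomial ring in finitely many variables. With the convention that $I^n=\K$ for $n\leq0$, put
\[
F_m\K[x]=\bigoplus_\gamma I^{|\gamma|-m}x^\gamma\qquad(m\in\Z).
\]
This filtration is increasing and exhaustive, it satisfies $F_mF_{m'}\subseteq F_{m+m'}$, and it is preserved by invertible linear changes of the variables. The \emph{weight} of $f\in\K[x]$ is
\[
\wt(f)=\inf\{m\mid f\in F_m\}\in\Z\cup\{-\infty\}.
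\]
By (R1) the associated graded ring is $\Kb[X,x]$, where the monomial $X^\alpha x^\gamma$ has weight $|\gamma|-|\alpha|$.

The next lemma is a form of the symmetry of weights in representations of $\mathrm{SL}_2$.

\begin{lemma}\label{lem:sl2}
Let $0\neq f\in\Kb[X,z]$ be a linear combination of monomials of weight $m$. Then $f(X,z+tX)$ has degree at least $m$ in $t$.
\end{lemma}

\begin{proof}
We work in $\Kb[X,z,t^{\pm1}]$. The substitution $X\mapsto X-t^{-1}z$ does not raise the degree in $t$, and it turns $f(X,z+tX)$ into $f(X-t^{-1}z,tX)$. The latter is non-zero, since $(X,z)\mapsto(X-t^{-1}z,tX)$ is an invertible linear change of variables. Under this change a monomial $X^\alpha z^\gamma$ of $f$ becomes $t^{|\gamma|}X^\gamma(X-t^{-1}z)^\alpha$. This involves only powers $t^i$ with $i\geq|\gamma|-|\alpha|=m$, and the claim follows.
\end{proof}

We identify $H\otimes H$ with $\K[z,z']$, so that $\Delta(f)=f(z\star z')$.

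\begin{proposition}\label{prop:growth}
If $f\in H$ has weight $m\geq1$, then $\wt(\Delta(f))\geq(q-1)m$.
\end{proposition}

\begin{proof}
Write $f(z+ts)=\sum_jf_j(z)t^j$. The operator $f\mapsto f_j$ replaces $j$ of the factors $z_i$ of a monomial by the corresponding $s_i$, in all possible ways. It therefore maps each $F_n$ into $F_{n-2j}$. On the associated graded ring it induces the same operator with $X$ in place of $s$. By Lemma \ref{lem:sl2}, applied to the class of $f$ in $F_m/F_{m-1}$, there is $e\geq m$ with $\wt(f_e)=m-2e$. Hence
\[
\mu:=\max_j\big(\wt(f_j)+qj\big)\ \geq\ m+(q-2)e\ \geq\ (q-1)m .
\]
It remains to prove that $\wt(\Delta(f))=\mu$.

Use $y=z+z'$ and $z'$ as variables in $\K[z,z']$. Then
\[
\Delta(f)=\sum_jf_j(y)\,c(s,y-z',z')^{qj}.
\]
By Lemma \ref{lem:cocycle}(3), the element $c(s,y-z',z')$ lies in $F_1$, and its class in $F_1/F_0$ is $\bar c=c(X,y-z',z')$. Let $\bar f_j\in\Kb[X,y]$ be the class of $f_j(y)$ in $F_{\mu-qj}/F_{\mu-qj-1}$. By the choice of $\mu$, not all the $\bar f_j$ vanish. We have $\Delta(f)\in F_\mu$, with class $\sum_j\bar f_j\,\bar c^{\,qj}$ in $F_\mu/F_{\mu-1}$.

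As an element of $\Fp[X,y,z']$, the polynomial $\bar c$ is non-zero and vanishes at $z'=0$, so it has positive degree in $z'$. Thus the $\Fp[X,y]$-algebra map $\Fp[X,y][t]\to\Fp[X,y,z']$ sending $t$ to $\bar c$ is injective. It stays injective after tensoring with $\Kb$ over the field $\Fp$. Therefore $\sum_j\bar f_j\,\bar c^{\,qj}\neq0$.
\end{proof}

\subsection{Representations and the classifying stack}

We can now prove our first main result.

\begin{theorem}\label{th:smooth}
Let $\K$ be a commutative $\Fp$-algebra and let $G=\Spec H$ be given by \eqref{eq:law}.
\begin{enumerate}
\item If $s$ is regular, then for every $V\in{^H\M_f}$ the coaction on $V/IV$ is trivial.
\item If $s$ is admissible, then $\can_H$ is not surjective and $G$ is not linear.
\end{enumerate}
In particular, over every noetherian $\Fp$-algebra of dimension at least three there is a non-linear smooth commutative affine group scheme, all of whose fibres are isomorphic to $\Ga^3$.
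\end{theorem}

\begin{proof}
Let $s$ be regular and let $\rho$ be a multiplicative matrix over $H$. Let $m$ be the largest weight of its entries, attained at $\rho_{ab}$. If $m\geq1$, then Proposition \ref{prop:growth} and \eqref{eq:mult} give
\[
(q-1)m\leq\wt(\Delta(\rho_{ab}))=\wt\Big(\sum_d\rho_{ad}(z)\,\rho_{db}(z')\Big)\leq2m .
\]
This is impossible, because $q\geq4$. So all the entries lie in $F_0H$, and in particular their non-constant coefficients lie in $I$. In other words,
\begin{equation}\label{eq:constant}
\rho\equiv\varepsilon(\rho)\pmod{IH}.
\end{equation}
Together with Lemma \ref{lem:coeff} this proves (1).

Now let $s$ be admissible. If $\can_H$ were surjective, then $z_1$ would be a linear combination of entries of multiplicative matrices. The same would hold over a $\K$-algebra in which $s$ is regular, contradicting \eqref{eq:constant}. Lemma \ref{lem:linear} completes the proof of (2). The last assertion follows from Lemma \ref{lem:admissible} and Proposition \ref{prop:group}.
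\end{proof}

\begin{remark}
A regular triple stays regular in every flat $\K$-algebra in which it does not generate the unit ideal. So for $\K=\Fp[s_1,s_2,s_3]$ the group $G$ is not linear over $\overline{\mathbb F}_p[[s_1,s_2,s_3]]$, nor locally for the \'etale or the fpqc topology. On the other hand, by Proposition \ref{prop:group} it is isomorphic to $\Ga^3$ over every Artin local $\K$-algebra.
\end{remark}

Recall that a noetherian algebraic stack has the \emph{resolution property} if every coherent sheaf on it is a quotient of a vector bundle. It is a \emph{quotient stack} if it has the form $[Y/\GL_n]$ for an algebraic space $Y$.

\begin{corollary}\label{cor:stack}
Over every field $F$ of positive characteristic there is a smooth algebraic stack of finite type, with affine diagonal, which does not have the resolution property and is not a quotient stack.
\end{corollary}

\begin{proof}
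Take $\K=F[s_1,s_2,s_3]$ and consider the classifying stack $BG$. Since $G$ is smooth and affine over $\K$, this stack is smooth and of finite type over $F$, and its diagonal is affine. Its coherent sheaves are the $H$-comodules that are finitely generated over $\K$, and its vector bundles are the objects of ${^H\M_f}$.

The span of $1$ and $z_1$ in $H/IH$ is a comodule killed by $I$ whose coaction is non-trivial. By Theorem \ref{th:smooth}(1) it is not a quotient of a vector bundle. Next, a quotient stack carries a vector bundle on whose fibres all stabilizers act faithfully, namely the one given by the standard representation of $\GL_n$. But the stabilizer $\Ga^3$ over the origin acts trivially on the fibre of every vector bundle on $BG$.
\end{proof}

\section{Reconstruction and rigidity in arbitrary characteristic}\label{sec:tree}

In this section $\K$ is any commutative ring with a triple $s$. We build two coalgebras by one construction: a commutative Hopf algebra which is not Galois, and a coalgebra which has no non-zero finitely generated projective comodule. The second one uses some odd variables.

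\subsection{Groups indexed by a binary tree}

For $j\geq0$ put $s^{[j]}=(s_1^{2^j},s_2^{2^j},s_3^{2^j})$, and let $I_j$ be the ideal generated by this triple. Note that $I_{j+1}\subseteq I_j^2$. Let $\cW$ be the set of finite words in the letters $0,1$, let $\cW^+$ be the subset of non-empty words, and write $|w|$ for the length of $w$.

We consider two parity functions $\pi:\cW^+\to\Z/2\Z$. The first is identically zero. The second takes the value $1$ exactly on the words in which every letter after the first is $0$. Both satisfy
\begin{equation}\label{eq:parity}
\pi(w)=\pi(w0)+\pi(w1)\qquad(w\in\cW^+).
\end{equation}
In a supercommutative algebra we require odd elements to have square zero. Let $H_\pi$ be the free supercommutative $\K$-algebra on generators $z_{w,i}$ of parity $\pi(w)$, for $w\in\cW^+$ and $i=1,2,3$. It is the tensor product of a polynomial algebra and an exterior algebra, so it is a free module with a basis of monomials.

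A point of $H_\pi$ in a supercommutative algebra $T$ is a family $z=(z_w)$ of triples in $T$, where $z_w$ has parity $\pi(w)$. For two points $z,z'$ and a word $w\in\cW$ of length $j$, put
\[
b_w(z,z')=\sum_{\tau\in\mathfrak S_3}\operatorname{sgn}(\tau)\,s_{\tau(1)}^{2^{j+1}}\,z_{w0,\tau(2)}\,z'_{w1,\tau(3)} .
\]
This is the determinant of $s^{[j+1]}$, $z_{w0}$ and $z'_{w1}$. By \eqref{eq:parity}, we obtain a new point $z\star z'$ by setting
\begin{equation}\label{eq:treelaw}
(z\star z')_w=z_w+z'_w+b_w(z,z')\,s^{[|w|]}\qquad(w\in\cW^+).
\end{equation}
Adding a multiple of $s^{[j+1]}$ to $z_{w0}$ or to $z'_{w1}$ does not change $b_w(z,z')$. Hence, for all $w\in\cW$,
\begin{equation}\label{eq:biadditive}
\begin{split}
b_w(z\star z',z'')&=b_w(z,z'')+b_w(z',z''),\\
b_w(z,z'\star z'')&=b_w(z,z')+b_w(z,z'').
\end{split}
\end{equation}
It follows that \eqref{eq:treelaw} is associative. Its unit is $0$, and the inverse of $z$ has components $-z_w+b_w(z,z)s^{[|w|]}$. Thus $H_\pi$ is a Hopf superalgebra, with $\varepsilon(z_{w,i})=0$ and
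\begin{equation}\label{eq:treedelta}
\Delta(z_{w,i})=z_{w,i}\otimes1+1\otimes z_{w,i}+s_i^{2^{|w|}}b_w .
\end{equation}
Here $H_\pi\otimes H_\pi$ is multiplied with the sign rule, and $b_w$ is evaluated at the points $z\otimes1$ and $1\otimes z$.

\begin{definition}
We denote by $L$ the Hopf superalgebra $H_\pi$ for the first parity function. It is an ordinary commutative Hopf algebra, and a polynomial ring in countably many variables.
\end{definition}

For the second parity function, the words $0$ and $1$ are odd. So $b_\emptyset$ is a sum of six even terms $\beta_1,\dots,\beta_6$, each of square zero. Put $J=\prod_k(1+\beta_k)\in H_\pi\otimes H_\pi$. Then $J(z,0)=J(0,z')=1$ and
\begin{equation}\label{eq:twist}
J(z\star z',z'')\,J(z,z')=J(z,z'\star z'')\,J(z',z'').
\end{equation}
Indeed, it is enough to check \eqref{eq:twist} when $\K$ is the polynomial ring $\Z[s_1,s_2,s_3]$, and hence when it is $\Q[s_1,s_2,s_3]$. There $J=\exp(b_\emptyset)$, and \eqref{eq:twist} follows from \eqref{eq:biadditive}.

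Since $J$ is even, \eqref{eq:twist} implies that $\Delta_J(h)=\Delta(h)J$ is coassociative, and $\varepsilon$ is a counit for it. This is the usual one-sided twisting of a comultiplication (cf.\ \cite{Mo}).

\begin{definition}
We denote by $C$ the coalgebra $(H_\pi,\Delta_J,\varepsilon)$ for the second parity function. We forget its grading and regard it as an ordinary coalgebra.
\end{definition}

\subsection{Descent along the tree}

Let $Z_{w,i}$ be the linear form, on $L$ or on $C$, which extracts the coefficient of the monomial $z_{w,i}$. Put
\[
\zeta_w=\sum_{i=1}^3s_i^{2^{|w|}}Z_{w,i}\quad(w\in\cW^+),\qquad\zeta_\emptyset=\varepsilon .
\]

\begin{lemma}\label{lem:bracket}
The relation
\begin{equation}\label{eq:bracket}
Z_{w0,1}*Z_{w1,2}-(-1)^{\pi(w0)\pi(w1)}\,Z_{w1,2}*Z_{w0,1}=s_3^{2^{|w|+1}}\zeta_w
\end{equation}
holds in $L^*$ for all $w\in\cW^+$, and in $C^*$ for all $w\in\cW$.
\end{lemma}

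\begin{proof}
We evaluate both sides on a monomial $h$. Only the component of bidegree $(1,1)$ of the coproduct of $h$ contributes to the left-hand side. By \eqref{eq:treedelta} and the definition of $J$, this component is
\begin{itemize}
\item $0$ in $L$ and $b_\emptyset$ in $C$, if $h=1$;
\item $s_i^{2^{|v|}}b_v$, if $h=z_{v,i}$;
\item $x\otimes y\pm y\otimes x$, if $h=xy$ is a product of two generators, with the minus sign exactly when both are odd;
\item $0$, if $h$ has degree at least three.
\end{itemize}
The form $Z_{w0,1}\otimes Z_{w1,2}-(-1)^{\pi(w0)\pi(w1)}Z_{w1,2}\otimes Z_{w0,1}$ vanishes on the tensors of the third kind. On $b_v$ it takes the value $s_3^{2^{|w|+1}}$ if $v=w$, and $0$ otherwise. This proves \eqref{eq:bracket}.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $s$ be regular and let $\rho$ be a multiplicative matrix over $L$ or over $C$. Then the matrix $Z_{w,i}(\rho)$ has its entries in $I_{|w|}$, for all $w\in\cW^+$ and all $i$. In the case of $C$, the matrix $\varepsilon(\rho)$ has its entries in $I_1$.
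\end{proposition}

\begin{proof}
By (R1) and (R2), for $a_1,a_2,a_3\in\K$ and $j\geq0$ we have
\begin{equation}\label{eq:division}
\sum_ia_is_i^{2^j}\in I_j^2\quad\Longrightarrow\quad a_1,a_2,a_3\in I_j .
\end{equation}
By \eqref{eq:mult}, we also have $(\xi*\eta)(\rho)=\xi(\rho)\eta(\rho)$ for all linear forms $\xi,\eta$.

Only finitely many generators occur in $\rho$, so $Z_{w,i}(\rho)=0$ for all sufficiently long $w$. We argue by descending induction on the length. Let $|w|=j\geq1$, and suppose that the claim holds for $w0$ and $w1$. By \eqref{eq:bracket}, the entries of $s_3^{2^{j+1}}\zeta_w(\rho)$ lie in $I_{j+1}^2$. By \eqref{eq:division}, the entries of
\[
\zeta_w(\rho)=\sum_is_i^{2^j}Z_{w,i}(\rho)
\]
then lie in $I_{j+1}\subseteq I_j^2$. A second use of \eqref{eq:division} shows that each $Z_{w,i}(\rho)$ has its entries in $I_j$.

In the case of $C$, relation \eqref{eq:bracket} is available for $w=\emptyset$ as well. It shows that the entries of $s_3^2\,\varepsilon(\rho)$ lie in $I_1^2$, and we conclude by \eqref{eq:division}.
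\end{proof}

\begin{theorem}\label{th:tree}
Let $s$ be an admissible triple in a commutative ring $\K$.
\begin{enumerate}
\item The map $\can_L$ is not surjective, so the commutative Hopf algebra $L$ is not Galois.
\item If $\Spec\K$ is connected, then the only object of ${^C\M_f}$ is the zero comodule.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\K'$ be a commutative $\K$-algebra in which $s$ is regular. Let $\mathfrak b\subsetneq\K$ be the inverse image of the proper ideal $I\K'$. The constructions of $L$ and $C$ commute with extension of scalars, so we may apply Proposition \ref{prop:descent} over $\K'$ to the matrices of Lemma \ref{lem:coeff}.

For $L$, we find that $Z_{0,1}$ maps the image of $\can_L$ into $\mathfrak b$. Hence $z_{0,1}$ is not in this image.

For $V\in{^C\M_f}$, we find that $\varepsilon(\rho)$ has its entries in $\mathfrak b$, so $V=\mathfrak bV$ by Lemma \ref{lem:coeff}. Thus $V$ has rank zero at any prime containing $\mathfrak b$. The rank is locally constant on $\Spec\K$, and therefore $V=0$.
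\end{proof}

\subsection{Rigidity without an antipode}

The coalgebra $C$ shows that the Galois hypothesis cannot be dropped from Proposition \ref{prop:saracco}, even for flat bialgebras.

\begin{corollary}\label{cor:ulbrich}
Suppose that $\Spec\K$ is connected and that $\K$ contains an admissible triple. Then there is a bialgebra $B$, free as a $\K$-module, which has no antipode and for which $\cU:{^B\M_f}\to\M_f$ is a monoidal equivalence onto the category $\M_f$ of finitely generated projective modules. In particular ${^B\M_f}$ is rigid.
\end{corollary}

\begin{proof}
Let $B=\bigoplus_{n\geq0}C^{\otimes n}$ be the tensor algebra of $C$. We give it the coalgebra structure of the direct sum of the coalgebras $C^{\otimes n}$, and this makes it a bialgebra. Every $V\in{^B\M_f}$ splits as $\bigoplus_nV_n$, where $V_n$ is a finitely generated projective comodule over $C^{\otimes n}$. For $n\geq1$, the coalgebra map $C\otimes\varepsilon^{\otimes(n-1)}:C^{\otimes n}\to C$ turns $V_n$ into an object of ${^C\M_f}$. So $V_n=0$ by Theorem \ref{th:tree}(2). Thus every object of ${^B\M_f}$ has the trivial coaction, and $\cU$ is an equivalence.

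Choose $x\in C$ with $\varepsilon(x)=1$. For any linear map $S:B\to B$, the element $\sum S(x_1)x_2$ lies in the ideal $\bigoplus_{n\geq1}C^{\otimes n}$, so it differs from $\varepsilon(x)1_B$. Hence $B$ has no antipode.
\end{proof}

Putting the three sections together, we obtain our second main result.

\begin{theorem}\label{th:main}
For a regular domain $\K$, the following are equivalent.
\begin{enumerate}
\item The Krull dimension of $\K$ is at most two.
\item Every flat coalgebra is Galois.
\item Every flat commutative Hopf algebra is Galois.
\item Every flat coquasi-bialgebra $B$ such that ${^B\M_f}$ is right rigid has a preantipode.
\item Every flat bialgebra $B$ such that ${^B\M_f}$ is right rigid has an antipode.
\end{enumerate}
If $\K$ has positive characteristic, they are also equivalent to each of the following.
\begin{enumerate}
\setcounter{enumi}{5}
\item Every flat affine group scheme of finite type over $\K$ is linear.
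\item Every smooth commutative affine group scheme over $\K$ is linear.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:dimtwo} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. Proposition \ref{prop:saracco} gives (2)$\Rightarrow$(4). We have (4)$\Rightarrow$(5) because a preantipode of a bialgebra is an antipode. Lemma \ref{lem:linear} gives (3)$\Rightarrow$(6), and (6)$\Rightarrow$(7) is clear.

If (1) fails, then $\K$ contains an admissible triple by Lemma \ref{lem:admissible}. Then (3) fails by Theorem \ref{th:tree}(1), and (5) fails by Corollary \ref{cor:ulbrich}. In positive characteristic, (7) fails by Theorem \ref{th:smooth}.
\end{proof}

\begin{remark}
The implications (1)$\Rightarrow$(6)$\Rightarrow$(7) hold in every characteristic. We leave open whether their converses hold for regular domains of characteristic zero. The Hopf algebra $L$ is not finitely generated, and the construction of Section \ref{sec:smooth} uses in an essential way that a power of a cocycle can again be a cocycle.
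\end{remark}

\end{document}
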